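\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{ThmA}{Theorem~A}
\newtheorem*{CorB}{Corollary~B}
\newtheorem*{ThmC}{Theorem~C}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\f}{\phi}
\newcommand{\dto}{\dashrightarrow}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Pic}{\mathrm{Pic}}

\begin{document}
\title{Foliations by curves invariant by rational maps}
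\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\f$ be a non-invertible rational self-map of a projective variety of any dimension, preserving a foliation by curves without rational first integral. We prove that on the closure of a very general orbit, and up to a finite cover, an iterate of $\f$ has a Latt\`es-like factor of full topological degree.
\end{abstract}

\maketitle

\section{Introduction}

We study pairs $(\cF,\f)$ in which $\cF$ is a singular holomorphic foliation by curves on a complex projective variety $X$, and $\f:X\dto X$ is a dominant rational map with $\f^*\cF=\cF$. On surfaces, the birational case is due to Cantat and Favre~\cite{CF} and the non-invertible case to Favre and Pereira~\cite{FP}. The latter prove that if $\cF$ has no rational first integral, then $\f$ is birationally conjugate to a map induced by an affine map of $\C^2$ on a quotient $\C^2/\Gamma$. In higher dimension, the closest result that we know is that of Lo Bianco, Pereira, Rousseau and Touzet~\cite{LPRT}. It concerns foliations of codimension one which are assumed to be transversely projective.

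The proof in~\cite{FP} rests on reduction of singularities and on the classification of foliated surfaces. We use neither, and work instead with Puiseux series and with the monodromy of the iterates of $\f$. By a \emph{torus bundle} we mean a principal $(\C^*)^s$-bundle over an abelian variety; the fiber or the base may be a point. Such a variety is a quotient $N=\C^k/\Gamma$, where $\Gamma\subset\Aff(\C^k)$ is nilpotent of class at most two and acts freely. Following~\cite{FP}, we call a finite \'etale endomorphism of $N$ \emph{Latt\`es-like} if it lifts to an affine map of $\C^k$.

\begin{ThmA}
Let $\cF$ be a foliation by curves without rational first integral on a projective variety $X$ of dimension $n\ge2$. Let $\f:X\dto X$ be a dominant rational map of topological degree $d\ge2$ preserving $\cF$.

Suppose that $\f$ has a Zariski dense orbit. Then $\f$ lifts to a map $\f'$ on a finite \'etale Galois cover $U'$ of a smooth open subset of a birational model of $X$, and:
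\begin{itemize}
\item there are a dominant morphism $\beta:U'\to N$ to a torus bundle and a Latt\`es-like map $\psi$ of $N$ such that $\beta\circ\f'=\psi\circ\beta$ and $\deg\psi=d$;
\item the lift of $\cF$ is generated by a rational vector field $v$ with $\f'_*v=\lambda v$, where $\lambda$ is an algebraic integer which is not a unit.
\end{itemize}
In general, the first assertion holds for an iterate $\f^m$ restricted to any component of the Zariski closure of a very general orbit, with $\deg\psi=d^m$.
\end{ThmA}

The equality $\deg\psi=d$ says that $\f'$ is birational along the components of the general fiber of $\beta$. Nothing is assumed about the singularities of $\cF$ or the dynamical degrees of $\f$.

Two features of the statement are forced from dimension three on, see \S\ref{S:ex}. First, $X$ need not be dominated by $\C^n$. Second, commutative groups no longer suffice: the duplication formula of the Weierstrass $\sigma$-function gives an example where $\Gamma$ is a Heisenberg group.

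We do not describe $\f$ along the fibers of $\beta$, so we do not recover the explicit normal forms of~\cite{FP} when $n=2$. One would like to reverse the order of the two pieces, and obtain a fibration on whose fibers $\f'$ is affine and on whose base it is birational. We have not been able to prove this. The question disappears when $\f$ is \emph{primitive}, that is, when it preserves no rational fibration over a base of dimension strictly between $0$ and $n$.

\begin{CorB}
Let $(\cF,\f)$ be as in Theorem~A, with $\f$ primitive. Then $X$ is birational to a finite quotient of an abelian variety or of $(\C^*)^n$, on which $\f$ lifts to an affine map and $\cF$ to a translation invariant foliation.
\end{CorB}

Our substitute for reduction of singularities is the first part of the next result. A divisor exceptional over $X$ is \emph{dicritical} if it is not invariant by the foliation. In dimensions two and three, their finiteness also follows from Seidenberg's theorem and from~\cite{MP}.

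\begin{ThmC}
A foliation by curves $\cF$ on a projective manifold $X$ has finitely many dicritical divisors. If $\cF$ has no rational first integral, and the complement of its invariant hypersurfaces has finite fundamental group, then every dominant rational map preserving $\cF$ is birational.
\end{ThmC}

This applies for instance to foliations of $\PP^n$ without invariant hypersurface.

\medskip

The paper is organized as follows. In Section~\ref{S:div} we prove Theorem~C, and show that $\f$ is an unramified self-covering of an open set up to codimension two. In Section~\ref{S:mon} we prove that the monodromy of such a map is virtually nilpotent. This step uses two theorems from the recent preprints~\cite{O1,O2}, both known earlier for $n\le3$. In Section~\ref{S:fac} we construct the factor, deduce Theorem~A and Corollary~B, and give the examples. The last two sections may be compared with the work of Nakayama and Zhang~\cite{NZ} on \'etale endomorphisms of projective manifolds.

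\section{Transverse divisors and ramification}\label{S:div}

In this section $X$ is a projective manifold of dimension $n\ge2$ with function field $K$, and $\cF$ is a foliation by curves with cotangent bundle $T^*\cF$.

\subsection{Divisors and rational maps}
A \emph{divisor over $X$} is a prime divisor $E$ on a smooth birational model, identified with the valuation $\ord_E$. It is \emph{transverse} if it is not invariant by $\cF$. Given a dominant map $\f:X\dto X$, the formula
\[
\ord_E\circ\f^*=e(E)\,\ord_{\f(E)}
\]
defines a divisor $\f(E)$ and a ramification index $e(E)\ge1$. The map $E\mapsto\f(E)$ is surjective.

\begin{lemma}\label{L:var}
Suppose that $\f$ preserves $\cF$. Then $E$ is transverse if and only if $\f(E)$ is. For a non-zero rational section $\eta$ of $T^*\cF$, the difference $\ord_E(\f^*\eta)-e(E)\,\ord_{\f(E)}(\eta)$ equals $e(E)-1$ if $E$ is transverse, and $0$ otherwise.
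\end{lemma}

Each order is computed on a model where the divisor appears. For surfaces this is part of~\cite[\S2]{FP}.

\begin{proof}
Choose coordinates $(t,c)$ at a general point of $\f(E)=\{t=0\}$. There are coordinates at the source in which $\f(t,c)=(t^e,c)$. If $\f(E)$ is transverse, take $c_1,\dots,c_{n-1}$ to be first integrals. Then $\cF$ is generated by $\partial_t$ on both sides. If $\f(E)$ is invariant, a non-vanishing generator $at\partial_t+\sum b_i\partial_{c_i}$ lifts to a non-vanishing vector field tangent to $E$.
\end{proof}

\subsection{Puiseux expansions}
Let $E$ be transverse, and let $x\in K^*$ vanish on $E$. At a general point of $E$ there are coordinates $(t,c)$ with $x=t^e$ in which $\cF$ is generated by $\partial_t$. Let $\theta$ be the rational vector field tangent to $\cF$ such that $\theta x=x$. It does not depend on $E$. Every $y\in K$ has an expansion
\[
y=\sum_{\gamma\in\frac1e\Z}y_\gamma(c)\,x^\gamma,\qquad \theta y=\sum\gamma\,y_\gamma(c)\,x^\gamma,
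\]
with coefficients in the field $\kappa$ of meromorphic germs in $c$. The \emph{exponents} of $y$ at $E$ are the $\gamma$ with $y_\gamma\neq0$. The least one is denoted by $w_E(y)$. An exponent is \emph{characteristic} if it is not in the group generated by $1$ and the smaller exponents.

The following bound is close in spirit to the theorem of Grigor'ev and Singer~\cite{GS} on series solutions of differential equations.

\begin{lemma}\label{L:char}
Given $x$ and $y$, the number of characteristic exponents of $y$ at $E$ is bounded independently of $E$.
\end{lemma}

\begin{proof}
Put $\mathbf y=(y,\theta y,\dots,\theta^ny)$, and choose a non-zero $P\in\C[Y_0,\dots,Y_n]$ with $P(\mathbf y)=0$. For a polynomial over $\kappa((x^{1/e}))$, call the coefficient of the lowest power of $x$ its initial form. Decompose $P(\mathbf y+Y)=\sum_{j\ge1}P_j(Y)$ into homogeneous parts, with initial forms $\bar P_j\in\kappa[Y]$. Except for fewer than $\deg P$ values of $\gamma$, the initial form of $P(\mathbf y+x^\gamma Y)$ is a single non-zero $\bar P_j$.

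Let $\gamma$ be a characteristic exponent for which this holds. Write $\mathbf y=\mathbf y_<+x^\gamma\mathbf u+\cdots$, where $\mathbf y_<$ collects the terms of lower order and $\mathbf u=y_\gamma\cdot(1,\gamma,\dots,\gamma^n)$. The polynomial $R(Y)=P(\mathbf y_<+x^\gamma Y)$ has initial form $\bar P_j(Y-\mathbf u)$. Multiplying $x^{1/e}$ by a suitable root of unity fixes $\mathbf y_<$ and multiplies $x^\gamma$ by some $\zeta\ne1$. This changes $R(Y)$ into $R(\zeta Y)$, so $\bar P_j(\zeta Y-\mathbf u)$ is proportional to $\bar P_j(Y-\mathbf u)$. Comparing the terms of degree $j$ gives
\[
\bar P_j(Y-\zeta^{-1}\mathbf u)=\bar P_j(Y-\mathbf u).
\]
Hence $\bar P_j$ is invariant by the translations in the direction $(1,\gamma,\dots,\gamma^n)$. Any $n+1$ such directions are independent and $\bar P_j$ is not constant, so each $j$ accounts for at most $n$ values of $\gamma$. The total is at most $(n+1)\deg P$.
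\end{proof}

\subsection{Finiteness of dicritical divisors}

\begin{prop}\label{P:fin}
A function $x\in K^*$ vanishes on only finitely many transverse divisors.
\end{prop}

\begin{proof}
Suppose that there are infinitely many, and fix a non-principal ultrafilter on their set. The words ``almost all'' refer to it. The functions with $w_E\ge0$ for almost all $E$ form a valuation ring $\cO$ of $K$. Its maximal ideal $\fm$ contains $x$ and $\theta\cO$.

\smallskip
\noindent{\bf 1.} \emph{If $y\in K$ restricts to a finite constant on each $E$, this constant is the same for almost all $E$.}

Let $L$ be the Lie derivative along $\theta$, and put $\eta=\frac{dx}x\wedge dy$. Take a linear relation over $K$ of minimal order
\begin{equation}\label{E:rel}
\sum_{i=0}^ka_iL^i\eta=\sum_{i=0}^k a_i\,\frac{dx}x\wedge d(\theta^iy)=0,
\end{equation}
normalized so that the $a_i$ lie in $\cO$ and not all in $\fm$. At $E$ we have $\eta=\frac{dx}x\wedge\sum h_l\,dc_l$, and the series $h_l=\partial y/\partial c_l$ have only positive exponents. They are annihilated by $\sum a_i\theta^i$. By minimality the matrix $(\theta^ih_l)_{i<k}$ has rank $k$, so their span over $\kappa$ has dimension at least $k$. It therefore contains series with $k$ distinct positive leading exponents. For almost all $E$, these exponents are roots of the non-zero polynomial $\sum (a_i|_E)\gamma^i$. Thus $0$ is not a root, and $a_0\notin\fm$.

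If the claim fails, then $y$ is transcendental over $\C$ modulo $\fm$. Choose a finitely generated algebra $S\subset\cO$ with fraction field $K$, containing $x$ and all the $a_i$ and $\theta^iy$ in~\eqref{E:rel}. Let $F$ be a divisor whose center on $\mathrm{Spec}\,S$ is $\fm\cap S$. Then $y|_F$ is not constant, $a_0|_F\ne0$, and $x,\theta y,\dots,\theta^ky$ vanish on $F$. The residue of~\eqref{E:rel} along $F$ is $\ord_F(x)\,(a_0\,dy)|_F\neq0$, a contradiction.

\smallskip
\noindent{\bf 2.} For $y\ne0$, the function $\theta y/y$ equals $w_E(y)$ on $E$. So $w_E(y)$ has the same value $w(y)$ for almost all $E$. Define
\[
y^{(0)}=y,\qquad \gamma_i=w(y^{(i)}),\qquad y^{(i+1)}=(\theta-\gamma_i)\,y^{(i)},
\]
stopping if we reach the zero function. Fix $i$. For almost all $E$, the first exponents of $y$ at $E$ are $\gamma_0<\dots<\gamma_i$, and the leading coefficient of $y^{(i)}$ is a non-zero rational multiple of $y_{\gamma_i}$. By Lemma~\ref{L:char} the $\gamma_i$ have a common denominator. Hence the sequence stops or tends to infinity.

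\smallskip
\noindent{\bf 3.} Complete $x$ to a transcendence basis $x,y_1,\dots,y_{n-1}$ of $K$. At $E$, write
\[
\omega=\frac{dx}x\wedge dy_1\wedge\dots\wedge dy_{n-1}=h\,\frac{dx}x\wedge dc_1\wedge\dots\wedge dc_{n-1}.
\]
The function $L\omega/\omega\in K$ equals $w_E(h)$ on $E$. So $w_E(h)$ has the same value $\mu$ for almost all $E$. Expanding $\omega$, we find for each such $E$ exponents $\delta_j$ of $y_j$ with
\[
\delta_1+\dots+\delta_{n-1}=\mu,\qquad d(y_1)_{\delta_1}\wedge\dots\wedge d(y_{n-1})_{\delta_{n-1}}\ne0.
\]
Since $\delta_j\ge w(y_j)$, the $\delta_j$ are bounded. By Step~2, there are fixed indices $i_j$ such that $\delta_j=w(y_j^{(i_j)})$ for almost all $E$. Let $q$ be a common denominator of the $\delta_j$. The functions $z_j=(y_j^{(i_j)})^q\,x^{-q\delta_j}$ are then algebraically independent on almost all $E$. For these divisors, $w_E$ extends the $x$-adic valuation of $\C(z_1,\dots,z_{n-1})(x)$. But $K$ is finite over this field, so there are only finitely many extensions. This is a contradiction.
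\end{proof}

The center of a dicritical divisor $E$ lies in the singular set of $\cF$. Indeed, the $n-1$ local first integrals at a regular point would be independent on $E$, and the center would be a hypersurface. Cover $X$ by finitely many affine open sets, and choose on each a non-zero function vanishing on the singular set. Proposition~\ref{P:fin} then shows that \emph{there are finitely many dicritical divisors}.

\subsection{Self-coverings}

\begin{definition}
A dominant rational self-map $\f$ of a smooth quasi-projective variety $U$ is a \emph{self-covering in codimension one} if the set of prime divisors of $U$ is totally invariant by $E\mapsto\f(E)$, and $e(E)=1$ for each of them.
\end{definition}

By purity of the branch locus, this means that $\f$ is the composition of an isomorphism in codimension one $U\dto U^+$ and a finite \'etale map $U^+\to U$. In particular, $\f$ induces an injective endomorphism $\f_*$ of $\pi_1(U)$ whose image has index $\deg\f$.

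\begin{prop}\label{P:cov}
Suppose that $\cF$ has no rational first integral. Blow up $X$ so that all transverse divisors appear on it, and let $U$ be the complement of the invariant hypersurfaces. Then every dominant map $\f$ preserving $\cF$ is a self-covering of $U$ in codimension one.
\end{prop}

\begin{proof}
By the theorem of Jouanolou and Ghys, see~\cite[Theorem~9.2]{LPRT}, $U$ is Zariski open and dense. Its prime divisors are exactly the transverse divisors, so they form a totally invariant set.

Suppose that $e(E_0)>1$ for a transverse $E_0$. Fix $k$, and choose a smooth model $X_k$ on which $\f^k(E)$ appears for every prime divisor $E\subset X$. Let $\cF_k$ be the foliation on $X_k$. By Lemma~\ref{L:var},
\[
T^*\cF=(\f^k)^*T^*\cF_k+\sum_{E\text{ transverse}}(e_k(E)-1)\,E,\qquad e_k(E)=\prod_{j<k}e(\f^j(E)).
\]
The coefficient of $E$ is at least the number of $j<k$ with $\f^j(E)=E_0$. Every $j$ occurs for some transverse $E$, so the coefficients add up to at least $k$. As the leaves are not rational curves, $T^*\cF_k$ is pseudo-effective~\cite{Br}, and so is its pull-back. Hence $T^*\cF$ has degree at least $k$ for a fixed polarization. This is absurd for large $k$.
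\end{proof}

\subsection{Proof of Theorem~C}
The first assertion was proved above. For the second, the open set $U$ of Proposition~\ref{P:cov} contains, up to codimension two, the complement of the invariant hypersurfaces in the original manifold. So $\pi_1(U)$ is finite, $\f_*$ is onto, and $\deg\f=1$. \qed

\section{The monodromy of the iterates}\label{S:mon}

\subsection{Basics}
By Amerik and Campana~\cite{AC}, the closures of the very general orbits of a dominant rational map are the fibers of an invariant rational map. In particular, there is a Zariski dense orbit if and only if all invariant rational functions are constant. This property passes to iterates, factors and lifts to finite covers. We shall also use the following results.

\begin{enumerate}
\item[(a)] \emph{A projective manifold having a rational self-map with a Zariski dense orbit has a virtually abelian fundamental group, and its Albanese map is onto with connected fibers.} Indeed, such a manifold is special in the sense of Campana: see~\cite{AC}, or apply the finiteness theorem of~\cite{BJ} to the compositions of the core map with the iterates. The first assertion is then the abelianity theorem~\cite{O1}, due to Campana and Claudon~\cite{CC} in dimension three. The second is in~\cite{Ca}.
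\item[(b)] \emph{A projective log canonical pair with rational boundary and pseudo-effective log canonical class has a minimal model}~\cite{O2}. After a dlt modification, this model is $\Q$-factorial and dlt.
\item[(c)] \emph{In a sequence $Y_0\leftarrow Y_1\leftarrow\cdots$ of finite covers of a klt variety, \'etale in codimension one and Galois over $Y_0$, all but finitely many maps are \'etale}~\cite[Theorem~1.1]{GKP}.
\item[(d)] \emph{A finite group of birational maps of a rationally connected variety has order bounded in terms of its exponent and of the dimension.} Indeed, by~\cite{PS,Bi} a subgroup of bounded index fixes a point on a smooth model. It is therefore linear, and Jordan's theorem applies.
\item[(e)] \emph{Let $G$ be a totally disconnected locally compact group with an automorphism whose iterates converge pointwise to $1$. Then $G=G_{\rm tor}\times G_{\rm div}$, where both factors are closed and characteristic, $G_{\rm tor}$ has finite exponent, and $G_{\rm div}$ is a finite product of unipotent algebraic groups over fields $\Q_p$}~\cite{GW,Wa}.
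\end{enumerate}

\subsection{Towers}

\begin{definition}
Let $\f$ be a dominant self-map of a projective manifold $X$, with a Zariski dense orbit. A \emph{tower} over $\f$ is a Galois extension $\hat K$ of $K=\C(X)$, unramified outside a hypersurface of $X$, together with an automorphism $\tau$ of $\hat K$ extending $\f^*$.
\end{definition}

If $\f$ is a self-covering of $U$ in codimension one, the function fields of the finite \'etale covers of $U$ generate a tower. Indeed, $U$ and $U^+$ have the same universal pro-\'etale cover.

The group $\Pi=\Gal(\hat K/K)$ is topologically finitely generated. The formula $\Phi(g)=\tau^{-1}g\tau$ defines an injective endomorphism of $\Pi$, whose image $\Gal(\hat K/\tau^{-1}K)$ has index $d=\deg\f$. Let $\Pi_j$ be the intersection of the open subgroups of index at most $j$. It is open and normal, and $\Phi(\Pi_j)\subset\Pi_j$. So its fixed field $K_j$ satisfies $\tau K_j\subset K_j$, and $\hat K$ is also a tower over the resulting lift of $\f$.

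Each finite group $\Pi/\Pi_j$ is the semidirect product of the kernel and the image of a high power of $\Phi$. In the limit we obtain Reid's decomposition~\cite{Re}, see also~\cite{vL}:
\[
\Pi=C\rtimes Q,\qquad C=\{g:\Phi^k(g)\to1\},\qquad \Phi(Q)=Q.
\]
The convergence is uniform on $C$. The group $G=\bigcup_k\tau^kC\tau^{-k}$ is normalized by $\Pi$. It is locally compact with $C$ as an open subgroup, and (e) applies to it. It is unchanged if $K$ is replaced by $K_j$.

\begin{prop}\label{P:tor}
For every tower, $G_{\rm tor}$ is trivial.
\end{prop}

\begin{proof}
Suppose not. Then $G_{\rm tor}$ is not discrete, so its compact open subgroups are infinite.

\smallskip
\noindent{\bf 1.} \emph{We may assume that $X$ is not uniruled.}

For a function field $K'$, let $L(K')\subset K'$ be the field of the maximal rationally connected quotient. It is algebraically closed in $K'$, it is not uniruled, and it increases in finite extensions. Let $\hat L$ be the union of the $L(K')$, over all finitely generated $K'\subset\hat K$ of transcendence degree $\dim X$. It is invariant by all $\C$-automorphisms of $\hat K$. Replacing $K$ by some $K_j$, we may assume that $\hat L$ is algebraic over $L=L(K)$.

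Then $\hat L\cap K=L$, so $\hat L/L$ is Galois, with group a quotient $\Pi/R$. Above all but finitely many prime divisors of a model of $L$, there is a divisor of $X$ of multiplicity one which is unramified in $\hat K$. So $\hat L/L$ is a tower, possibly over a point.

The image of $R$ in $\Pi/\Pi_j$ acts faithfully on the rationally connected variety defined by $K_j/L(K_j)$. By (d), $R\cap G_{\rm tor}$ is finite. Thus $C\cap G_{\rm tor}$ has non-trivial image in $\Pi/R$, and the new tower is again a counterexample.

\smallskip
\noindent{\bf 2.} \emph{Choice of a model.}

For a real valuation $w$ of $K$, put $\f(w)=w\circ\tau$. Fix an extension $\hat w$ to $\hat K$, with inertia group $I_w\subset\Pi$. The preimages of $w$ by $\f^k$ are the restrictions $w'$ of the valuations $\hat w\circ g\circ\tau^{-k}$ with $g\in\Pi$, and
\begin{equation}\label{E:in}
g\,\Phi^k(I_{w'})\,g^{-1}=I_w\cap g\,\Phi^k(\Pi)\,g^{-1}.
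\end{equation}
The index of this group in $I_w$ is the ramification index. It is a product of integers at most $d$.

Call a divisor over $X$ \emph{branched} if its inertia group is non-trivial. Choose $X$ so that the branched divisors on it lie in a simple normal crossing divisor. At a stratum of codimension $r$ we have a local monodromy map $\Z^r\to\Pi$. The inertia group of a divisor $E$ centered in this stratum is topologically generated by the image of the vector of orders along $E$ of the $r$ local equations. The images of these finitely many maps contain finitely many torsion elements. So after replacing $K$ by some $K_j$, every branched divisor has infinite inertia. By~\eqref{E:in}, the set of branched divisors is then totally invariant, and $e(E)=1$ for the others.

Choose a normal crossing model of the new field. After blowing up strata, the kernel of each local monodromy map, tensored with $\R$, meets the cone $\R_{\ge0}^r$ along a face; this device is used in~\cite{Bb}. Let $B$ be the sum of the branched divisors on $X$. These correspond to the rays outside those faces, so every divisor centered in $B$ is branched. Writing $A$ for log discrepancies, we conclude that the pair $(X,B)$ has the following property.
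\begin{itemize}
\item[$(*)$] It is log canonical, its boundary is the sum of the branched divisors on the model, and $A(E)\ge1$ for every unbranched $E$.
\end{itemize}

Since $X$ is not uniruled, $K_X$ is pseudo-effective~\cite{BDPP}. By (b), $(X,B)$ has a $\Q$-factorial dlt minimal model $(Y,B_Y)$. Log discrepancies do not decrease, so $(Y,B_Y)$ satisfies $(*)$.

\smallskip
\noindent{\bf 3.} \emph{The function $A=A_{Y,B_Y}$ satisfies $A\circ\f=A$.}

Let $Y'$ be the normalization of $Y$ in $\tau^{-1}K$, and let $B'$ be the reduced preimage of $B_Y$. Then $K_{Y'}+B'$ is the pull-back of $K_Y+B_Y$, so it is nef. Through $\tau$, we view $Y'$ as a model of $K$. Its log discrepancy function is $A\circ\f$, and it satisfies $(*)$. Take a common resolution $p:W\to Y$, $p':W\to Y'$, and let $B_W$ be the sum of the branched divisors on $W$. By $(*)$,
\[
K_W+B_W=p^*(K_Y+B_Y)+F=p'^*(K_{Y'}+B')+F',
\]
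where $F$ and $F'$ are effective, and exceptional for $p$ and $p'$ respectively. The negativity lemma, applied to $p$ and to $p'$, gives $F=F'$. So the two pairs have the same log discrepancies.

It follows that the set $\{A=0\}$ of real valuations is totally invariant; see~\cite{JM} for log discrepancies of real valuations. As the pair is dlt, this set consists of the valuations which are monomial at the generic point of a stratum of $B_Y$.

\smallskip
\noindent{\bf 4.} Put $D=C\cap G_{\rm div}$. It is normal in $\Pi$, and $C/D$ is infinite of finite exponent. Let $P$ be the image of $\Pi$ in the product of the permutation groups of the finite sets
\[
\Omega_k=\Pi/D\,\Phi^k(\Pi)=C/D\,\Phi^k(C).
\]
Then $P$ contains $C/D$. \emph{We claim that the inertia group of each component of $B_Y$ has finite image in $P$.}

For a stratum $S$ of $B_Y$ of codimension $r$, let $I_S$ be the image of $\hat\Z^r$ by the local monodromy. By Abhyankar's lemma, it is the inertia group of any monomial valuation at $S$ with rationally independent weights. It suffices to treat $I=I_S$ for a minimal stratum $S$. Fix such a valuation $w$ at $S$.

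Let $\f^k(w')=w$. By Step~3, $w'$ is monomial with positive weights at a stratum $S'$, of codimension $r'$. It has rational rank $r$, so $r'\ge r$. Perturb its weights to get a valuation $w''$ of rational rank $r'$. By continuity, $\f^k(w'')$ is positive on the ideal of $S$. Its center is a stratum, hence equals $S$, and so $r'\le r$. Thus $w'$ has independent weights, and $I_{w'}$ is conjugate to $I_{S'}$.

Let $J\subset I$ be the stabilizer of a point of some $\Pi/\Phi^k(\Pi)$, and denote images in $Q=\Pi/C$ by a bar. By~\eqref{E:in}, we have $\bar J=\vartheta(\bar I_{S'})$ for some stratum $S'$ and some $\vartheta\in\Aut(Q)$. Suppose that the indices $[\bar I:\bar J]$ are unbounded. Their prime factors are at most $d$, and $\Aut(Q)$ is compact. So we can find a prime $\ell$ and a sequence along which the $\ell$-part of the index tends to infinity, $S'$ is fixed, and $\vartheta$ converges to an automorphism $\vartheta_\infty$. The Sylow $\ell$-subgroups of $\bar I_{S'}$ and $\bar I$ are finitely generated $\Z_\ell$-modules of the same rank. The map $\vartheta_\infty$ between them is injective, so its cokernel is finite. By Nakayama's lemma all nearby maps have the same image, a contradiction.

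So these indices are bounded. The image of $I$ in $\Pi/D$ maps to $Q$ with finite kernel, because this kernel has finite exponent and lies in a quotient of $\hat\Z^r$. Hence the orbits of $I$ on the sets $\Omega_k$ have bounded size. The image of $I$ in $P$ therefore has finite exponent, and so it is finite.

\smallskip
\noindent{\bf 5.} Let $K_P/K$ be the extension with group $P$. On $Y$ it ramifies only along the components $B_i$ of $B_Y$, with finite indices $m_i$. Take a finite Galois subextension with the same indices. The pair $(Y,\sum(1-1/m_i)B_i)$ is klt, so the normalization of $Y$ in this subextension is klt. The rest of $K_P$ is \'etale in codimension one above it, and by (c) it is \'etale above a further finite cover.

For large $j$, an open subgroup of $P$ is thus a quotient of the profinite fundamental group of a smooth projective model of $K_j$. By (a), $P$ has an open subgroup which is a quotient of some $\hat\Z^m$. Such a group has no infinite subgroup of finite exponent, whereas $P$ contains $C/D$. This is a contradiction.
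\end{proof}

\subsection{Linear representations}
From now on $\f$ is a self-covering of $U$ in codimension one with a Zariski dense orbit. We use the tower for which $\Pi$ is the profinite completion of $\pi_1(U)$. Let $U_j\to U$ be the cover defined by $\Pi_j$. The lift $\f_j$ of $\f$ is again a self-covering in codimension one.

\begin{lemma}\label{L:lin}
Every complex linear representation of $\pi_1(U)$ has virtually nilpotent image.
\end{lemma}

Cadorel, Deng and Yamanoi~\cite{CDY} prove this for special varieties. We deduce it from their factorization theorem, by a rigidity argument like that of~\cite{BJ}.

\begin{proof}
Suppose first that a subgroup of finite index has a Zariski dense representation in a connected semisimple group $H\neq1$. We apply~\cite[Corollary~B]{CDY} and replace $U$ by some $U_j$. This gives a smooth variety $Y$ of log general type, a Zariski dense representation $\varrho:\pi_1(Y)\to H$, and a dominant morphism $h$ to $Y$ from the complement of a subset of codimension two in $U$. Moreover $\varrho$ is big: it has infinite image on the normalization of every positive dimensional subvariety through a very general point.

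The maps $h_k=h\circ\f^k$ are also morphisms to $Y$ outside codimension two. They are distinct, since no iterate of $\f$ has a non-constant invariant function. Choose $m$ such that the log $m$-canonical map of $Y$ is birational. The $h_k$ pull back log $m$-canonical forms to sections of $\mathrm{Sym}^m\Omega^{\dim Y}_U$ with logarithmic poles at infinity. These sections form a finite dimensional space, so the graphs of the $h_k$ have bounded degree.

In a bounded family, being dominant and being a morphism to $Y$ outside codimension two are constructible conditions. So there is a non-constant family of such maps, parametrized by a smooth curve $T$. After shrinking $T$, it defines a morphism $F$ to $Y$ outside a subset of codimension two of $U\times T$. Then $\varrho\circ F_*$ is a representation of $\pi_1(U)\times\pi_1(T)$. The first factor has dense image, so the second maps to the center of $H$, which is finite. The curves $t\mapsto F(x,t)$ contradict bigness.

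Thus every representation has virtually solvable image. Passing to some $U_j$, we may assume that its Zariski closure is connected and solvable. If this group is not nilpotent, it maps onto $\Aff(\C)$. We then get a character $\chi$ of infinite order with $H^1(U,\chi)\ne0$. By~\cite{Ar,ACM}, $\chi$ is the pull-back of a character with the same properties under a dominant map to an orbifold curve. The group of this orbifold is not virtually abelian, so it is a lattice in $\mathrm{PSL}(2,\R)$. This contradicts the first part of the proof.
\end{proof}

\begin{prop}\label{P:nil}
For large $j$, the group $\pi_1(U_j)$ has a torsion-free nilpotent quotient whose kernel is contained in $(\f_j)_*\pi_1(U_j)$.
\end{prop}

\begin{proof}
By Proposition~\ref{P:tor} and (e), $G$ is a finite product of unipotent groups $G_p$ over distinct fields $\Q_p$. The group $Q$ acts on $G_p$ through automorphisms of its Lie algebra $\mathfrak g_p$. We get a homomorphism
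\[
\Pi=C\rtimes Q\longrightarrow\prod_pG_p\rtimes\Aut(\mathfrak g_p)
\]
whose kernel lies in $Q$. Each $\Q_p$ embeds in $\C$ as a field, so the target is linear over $\C$. By Lemma~\ref{L:lin}, the image of $\pi_1(U)$ is virtually nilpotent. It is finitely generated, so the image of $\pi_1(U_j)$ is torsion-free and nilpotent for large $j$.

The automorphism $\Phi$ of $Q$ maps the open subgroup $Q\cap\Pi_j$ into itself, hence onto itself. So the kernel lies in $\Phi(\Pi_j)$, which is the subgroup defining the cover $U_j^+\to U_j$.
\end{proof}

\section{The Latt\`es-like factor}\label{S:fac}

\begin{thm}\label{T:fac}
Let $\f$ be a self-covering of $U$ in codimension one with a Zariski dense orbit. For large $j$, there are a dominant morphism $\beta:U_j\to N$ to a torus bundle and a Latt\`es-like map $\psi$ such that $\beta\circ\f_j=\psi\circ\beta$ and $\deg\psi=\deg\f$.
\end{thm}

The proof occupies the next three subsections. We replace $(U,\f)$ by the pair $(U_j,\f_j)$ of Proposition~\ref{P:nil}. Write $U=X\setminus H$, where $X$ is a projective manifold and $H$ has simple normal crossings.

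\subsection{Construction}
Let $\alpha:X\to A$ be the Albanese map, and put $k=\C(A)$. By (a), $\alpha$ is onto with connected fibers. The map $\f$ induces a surjective affine map $\psi_A$ of $A$.

Every prime divisor of $A$ is dominated by a divisor of $U$. Indeed, let $\Delta$ be the sum of the finitely many which are not. Then $\psi_A^{-1}(\Delta)\subset\Delta$, so $\psi_A^*\Delta=\Delta$. On the quotient of $A$ by the connected stabilizer of $\Delta$, the induced map preserves an ample divisor, and so has finite order. There is a dense orbit, so this quotient is a point and $\Delta=0$.

Let $\cM$ be the group of functions $u\in K^*$ whose divisor on $U$ is the pull-back of a divisor $D_u$ of $A$. By the above, $D_u$ is unique. The group $\cM/k^*$ is free of finite rank, since a class is determined by its orders along the components of $H$ which dominate $A$. Choose $u_1,\dots,u_s$ representing a basis.

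Let $\pi:N\to A$ be the fiber product of the $\C^*$-bundles associated with the $\cO(-D_{u_i})$. The $u_i$ define a morphism $\beta:U\to N$ over $A$. Every $u\in\cM$ is the pull-back of a rational function on $N$ with divisor $\pi^*D_u$, which we still denote by $u$.

We have $\f^*\cM\subset\cM$ and $D_{\f^*u}=\psi_A^*D_u$. Moreover $\f^*$ is injective on $\cM/k^*$, because $k$ is algebraically closed in $K$. So $\f^*u_i=a_i\prod u_j^{m_{ij}}$, with $a_i\in k^*$ and $\det(m_{ij})\ne0$. These formulas define a finite \'etale map $\psi:N\to N$ over $\psi_A$ such that $\beta\circ\f=\psi\circ\beta$.

Write $A=V/\Lambda$. By the Appell--Humbert theorem, $N$ is the quotient of $V\times\C^s$ by a group $\Gamma$ of affine maps of the form
\[
(z,\zeta_i)\mapsto(z+\omega,\ \zeta_i+h_i(z,\omega)+\mathrm{const}),\qquad\omega\in\Lambda,
\]
where the Hermitian forms $h_i$ represent the Chern classes. A lift of $\psi$ reads $(z,\zeta_i)\mapsto(\psi_A(z),\sum m_{ij}\zeta_j+g_i(z))$ with $g_i$ entire. Since $\psi_A^*h_i=\sum m_{ij}h_j$, the form $dg_i$ is $\Lambda$-periodic. So $g_i$ is affine and $\psi$ is Latt\`es-like.

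\subsection{Dominance}
We must show that the monomials in the $u_i$ are linearly independent over $k$. Otherwise a minimal relation gives
\[
w_1+\dots+w_m=1,
\]
where the $w_i\in\cM\setminus k^*$ are linearly independent over $k$. The map $\f^j$ sends a general fiber of $\alpha$ dominantly to a general fiber. So the functions $w_i\circ\f^j$ are also independent over $k$, and they satisfy the same equation.

Restrict them to a very general complete intersection curve in a very general fiber. Their zeros and poles lie in a fixed finite set, the trace of $H$, and no subsum vanishes. By the theorem of Brownawell and Masser~\cite{BM}, their degrees are bounded in terms of $m$, the genus and the size of this set. So their classes in $\cM/k^*$ take finitely many values.

Hence $w_i\circ\f^{j'}=b_i\cdot(w_i\circ\f^j)$ for some $j<j'$, with $b_i\in k^*$ for all $i$. Both families add up to $1$, so independence gives $b_i=1$. Then $w_1$ is a non-constant invariant function of $\f^{j'-j}$, a contradiction.

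\subsection{The degree}
We use the following remark twice. Suppose that $D$ is a divisor on $A$, that $R$ is supported on $H$, and that $\alpha^*D-R$ vanishes in $H^2(X,\Q)$. Since $\Pic^0(X)=\alpha^*\Pic^0(A)$, we may pass to a multiple and change $D$ by an algebraically trivial divisor to get $\alpha^*D-R=\dv(u)$. Then $u\in\cM$ and $D_u=D$.

\emph{The map $\beta^*$ is bijective on $H^1(\cdot,\Q)$.} It is injective because $\beta$ is dominant. Let $c\in H^1(U,\Q)$ have residue $R$ along $H$. Then $R$ is homologically trivial. After passing to a multiple, the remark gives $u$ with $D_u$ algebraically trivial. Choose a class $c'$ on $A\setminus D_u$ with residue $D_u$. The class $\pi^*c'-\frac1{2\pi i}\frac{du}u$ has no residue on $N$, so it extends to $N$. Its pull-back has residue $R$, so it differs from $c$ by an element of $H^1(X,\Q)=\alpha^*H^1(A,\Q)$.

\emph{The map $\beta^*$ is injective on $H^2(\cdot,\Q)$.} Suppose that $\beta^*c=0$. Some locally closed subvariety of $U$ is finite and \'etale over a dense open subset of $N$. So $c$ vanishes on this open set, and is the class of a $\Q$-divisor. As $\Pic(A)\to\Pic(N)$ is onto, a multiple of $c$ is the class of some $\pi^*D$. The class of $\alpha^*D$ vanishes on $U$, so by the remark we may assume that $D=D_u$. Then $\pi^*D$ is principal, and $c=0$.

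Since $N$ is aspherical, $\beta_*:\pi_1(U)\to\Gamma$ is therefore bijective on $H_1(\cdot,\Q)$ and onto on $H_2(\cdot,\Q)$. By Stallings' theorem~\cite[Theorem~7.3]{St}, its kernel dies in every torsion-free nilpotent quotient of $\pi_1(U)$. Proposition~\ref{P:nil} gives $\ker\beta_*\subset\f_*\pi_1(U)$. The image $\Gamma_0$ of $\beta_*$ has finite index in $\Gamma$, and $\psi_*$ is injective. So
\[
\deg\f=[\pi_1(U):\f_*\pi_1(U)]=[\Gamma_0:\psi_*\Gamma_0]=[\Gamma:\psi_*\Gamma]=\deg\psi.
\]
This proves Theorem~\ref{T:fac}. \qed

\subsection{Proof of Theorem~A and Corollary~B}
By Proposition~\ref{P:cov}, $\f$ is a self-covering of some $U$ in codimension one. If it has a dense orbit, the first assertion of Theorem~A is Theorem~\ref{T:fac}, with $U'=U_j$.

The integer $d$ is the absolute value of the determinant of $\psi_*$ on the rational Lie algebra of $\Gamma$. The eigenvalues on this algebra are products of eigenvalues on $H_1(N,\Q)$. As $d\ge2$, one of the latter is not a unit. So the quasi-Albanese variety of $N$ has a non-trivial equivariant quotient $N_1$, on whose first homology no eigenvalue is a unit.

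Pull back the invariant $1$-forms of $N_1$ to $U'$ and restrict them to the leaves. We obtain a finite dimensional space stable by $\f'$. It is not zero, since $\cF$ has no rational first integral. Let $\omega$ be an eigenvector, with eigenvalue $\lambda$. The vector field $v$ tangent to the foliation with $\omega(v)=1$ satisfies $\f'_*v=\lambda v$.

In general, \cite{AC} provides a rational map $\rho$ with irreducible general fiber, and an iterate $\f^m$ with $\rho\circ\f^m=\rho$ which has a dense orbit on the very general fiber. Remove from $U$ the indeterminacy set of $\rho$, and factor $\f^m$ as $U\dto U^+\to U$. A general fiber meets a given subset of codimension two in codimension at least two. So $\f^m$ restricts to a self-covering in codimension one of this fiber, of degree $d^m$, and Theorem~\ref{T:fac} applies. This proves Theorem~A.

\begin{proof}[Proof of Corollary~B]
A primitive map has a dense orbit. Let $\Delta$ be the Galois group of $U'\to U$. A subfield of $\C(U')$ stable by $\Delta$ and by $\f'$ meets $\C(X)$ in a $\f$-stable subfield of the same transcendence degree. This degree is therefore $0$ or $n$.

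This applies to $\C(A)$ and $\C(N)$, which are canonically attached to $U'$. So $N$ has dimension $n$, and is an abelian variety or $(\C^*)^n$. In both cases $\beta$ is the quasi-Albanese map. By~\cite[Theorem~C]{LPRT}, this map has irreducible general fiber whenever a map with a dense orbit pulls the boundary back into itself. Hence $\beta$ is birational, and $\Delta$ acts on $N$ by affine maps.

Let $\psi_0$ be the linear part of $\psi$. The foliation is a pull-back by $\psi^j$, so it is invariant by the translations in $\ker\psi_0^j$ for all $j$. It is thus invariant by the identity component $N_0\ne0$ of the Zariski closure of their union. For $\delta\in\Delta$ there is $\delta'\in\Delta$ with $\psi^j\circ\delta=\delta'\circ\psi^j$. So $\C(N/N_0)$ is stable by $\Delta$, as well as by $\psi$. We conclude that $N_0=N$.
\end{proof}

\subsection{Two examples}\label{S:ex}
Let $\xi$ be a rational vector field without first integral on any variety $Y$, for instance on a curve of genus two. On $Y\times\C^*\times\C^*$, the vector field
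\[
v=\xi+c\,x\partial_x+xy\,\partial_y
\]
is invariant by $\f(p,x,y)=(p,2x,y^2)$. A solution $h\in\C(Y)^*$ of $\xi h=\mathrm{const}\cdot h$ has its divisor in a fixed hypersurface. So for very general $c$, no non-zero integer multiple of $c$ is a logarithmic derivative in $\C(Y)$. No non-zero multiple of $x$ is one in $\C(Y)(x)$, since there logarithmic derivatives have no pole at $x=\infty$. Hence $v$ has no rational first integral. When $Y$ is of general type, the variety is not dominated by $\C^n$.

Next let $\wp,\zeta,\sigma$ be the Weierstrass functions of a lattice with basis $\omega_1,\omega_2$ and quasi-periods $\eta_1,\eta_2$. By Legendre's relation, the two affine maps
\[
(z,p,q)\mapsto\big(z+\omega_j,\ p-\eta_j,\ q-\eta_j(z+\omega_j/2)+\pi i\big)
\]
generate a Heisenberg group $\Gamma$. The quotient $\C^3/\Gamma$ is algebraic, with function field generated by $\wp(z)$, $\wp'(z)$, $\zeta(z)+p$ and $\sigma(z)e^q$. The vector field and the map
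\[
v=\partial_z+p\,\partial_q,\qquad \f(z,p,q)=(2z,2p,4q)
\]
descend to it, and $\f_*v=2v$. The identities $\zeta(2z)=2\zeta+\wp''/(2\wp')$ and $\sigma(2z)=-\wp'\sigma^4$ show that $\f$ is rational, of degree $16$. The leaf $p=q=0$ is Zariski dense, because $\wp,\zeta,\sigma$ are algebraically independent. Restricting functions to this leaf, we see that $v$ has no rational first integral and that $\f$ has no non-constant invariant function.

Since $\bigcap_j\f_*^j\Gamma$ is trivial, $\Gamma$ acts faithfully on the tree of preimages of a point. So the monodromy of the iterates is not virtually abelian, and $\f$ is not a finite quotient of an affine map of a commutative algebraic group. The factor of Theorem~A is obtained by forgetting $p$.

\end{document}
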